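\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dsep}{dsep}
\DeclareMathOperator{\dcov}{dcov}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Separation distance of minimal energy points]{On the separation distance of minimal Riesz and fractional Green energy points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ points on a compact $n$--dimensional Riemannian manifold that minimize the energy given by the kernel of $\Delta^{-\alpha}$. For every $0<\alpha<n/2+1$ we prove that their separation distance and covering radius both have the optimal order $N^{-1/n}$. This extends Criado del Rey's separation theorem for the Green energy, which is the case $\alpha=1$. On the sphere $\S^n$, $n\geq2$, we obtain the same conclusion for the Riesz $s$--energy for every $s>-2$, the logarithmic energy included. This settles the separation problem for $s<n-2$ and for $s=n$, and the range $s>-2$ is best possible.
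\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(\M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $n\geq2$, with volume $V$ and distance $d$. We write $\Delta=-\operatorname{div}\nabla$, $\lambda_1$ for its first positive eigenvalue, $p_t(x,y)$ for the kernel of $P_t=e^{-t\Delta}$, and $q_t=p_t-V^{-1}$. For $\alpha>0$ the \emph{fractional Green's function}
\[
G_\alpha(x,y)=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}q_t(x,y)\,dt
\]
is the kernel of $\Delta^{-\alpha}$, and $G_1$ is the usual Green's function. The energy of a configuration $\omega_N=(x_1,\dots,x_N)\in\M^N$, $N\geq 2$, for a kernel $K$ is
\[
E_K(\omega_N)=\sum_{i\neq j}K(x_i,x_j).
\]
We allow repeated points a priori. On the unit sphere $\S^n\subset\R^{n+1}$ the classical choices are the Riesz and logarithmic kernels
\[
K_s(x,y)=\tfrac1s\|x-y\|^{-s}\quad(s\neq0),\qquad K_0(x,y)=-\log\|x-y\|.
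\]
For $-2<s<n$, the kernel $K_s$ has the same type of singularity as $G_\alpha$ with $\alpha=(n-s)/2$.

The \emph{separation distance} and the \emph{covering radius} of $\omega_N$ are
\[
\dsep(\omega_N)=\min_{i\neq j}d(x_i,x_j),\qquad \dcov(\omega_N)=\max_{x\in\M}\min_j d(x,x_j).
\]
By comparing volumes, the best one can hope for is $\dsep(\omega_N)\geq cN^{-1/n}$, in which case the points are called \emph{well--separated}, and $\dcov(\omega_N)\leq CN^{-1/n}$.

Criado del Rey \cite{CdR} proved that minimizers of $E_{G_1}$ are well--separated on every $\M$. On $\S^n$, minimizers of $E_{K_s}$ are known to be well--separated for $n-2\leq s<n$ \cite{Dah,RSZ,DM,KSS,DS,BDS} and for $s>n$ \cite{KS}; see \cite{HRSV} for other sets and \cite{BHS} for a general account. For $0<s<n-2$, Damelin and Maymeskul \cite{DM} obtained the lower bound $cN^{-1/(s+2)}$. Whether minimizers are well--separated for $0\leq s<n-2$ is recorded as an open problem in the recent work \cite{BKMS}, and for the logarithmic energy already in \cite{CdR}. We know of no bound of optimal order for $-2<s<0$, and for $s=n$ the best bound we know of is $c(N\log N)^{-1/n}$ \cite{KS}. The optimal covering radius was obtained for $s=n-1$ in \cite{Dah} and for $s>n$ in \cite{HSW}. In Euclidean space there are related local estimates for Coulomb and Riesz gases with $s\geq n-2$ \cite{RNS,AS,PS,Lew}.

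The known arguments for $n-2\leq s<n$, including the one with harmonic balls in \cite{CdR}, move a single point and then apply a maximum principle. For $\alpha>1$, that is, for $s<n-2$, the operator $\Delta^\alpha$ has no maximum principle. We also move only one point at a time, but we replace the maximum principle by a blow--up argument and a Liouville theorem. The method applies to the following kernels.

\begin{definition}\label{def:adm}
Let $0<\alpha<n/2+1$. A kernel $K$ is \emph{admissible of order $\alpha$} if
\[
K(x,y)=\int_0^\infty w(t)q_t(x,y)\,dt,\qquad w(t)=t^{\alpha-1}a(t),
\]
where $a\in C^1([0,\infty))$ is positive and $a(t)+|a'(t)|\leq Ce^{\Lambda t}$ for some $0\leq\Lambda<\lambda_1$. A configuration is \emph{stable} if, for every $i$, the point $x_i$ is a global minimum of
\[
U_i(x)=\sum_{j\neq i}K(x,x_j).
\]
\end{definition}

The kernel $G_\alpha$ is admissible for $0<\alpha<n/2+1$. Minimizers of $E_K$ exist by lower semicontinuity, and they are stable. Our first result says that stable configurations are uniformly distributed down to the scale $N^{-1/n}$. It is proved in Section \ref{sec:density}.

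\begin{theorem}\label{thm:density}
Let $K$ be admissible of order $\alpha$, and let
\begin{equation}\label{eq:beta}
\max\{0,\alpha-1\}<\beta<\min\{\alpha,n/2\}.
\end{equation}
There is a constant $C_0$ such that every stable configuration satisfies, with $T=C_0N^{-2/n}$,
\[
\Big|\frac VN\sum_{j=1}^Np_t(x,x_j)-1\Big|\leq\Big(\frac Tt\Big)^{\beta}\qquad\text{for all }x\in\M,\ t\geq T/2.
\]
\end{theorem}

The interval \eqref{eq:beta} is nonempty exactly when $0<\alpha<n/2+1$. In Section \ref{sec:general} we deduce the following theorem.

\begin{theorem}\label{thm:general}
Let $K$ be admissible of order $\alpha$, for instance $K=G_\alpha$ with $0<\alpha<n/2+1$. There are constants $c,C>0$ such that every stable configuration of $N\geq2$ points, and in particular every minimizer of $E_K$, satisfies
\begin{equation}\label{eq:main}
\dsep(\omega_N)\geq cN^{-1/n},\qquad\dcov(\omega_N)\leq CN^{-1/n}.
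\end{equation}
If $\alpha>1/2$, then moreover $\M$ can be partitioned into measurable sets $A_1,\dots,A_N$ with
\begin{equation}\label{eq:partition}
\vol(A_i)=V/N,\qquad A_i\subset B(x_i,CN^{-1/n}).
\end{equation}
\end{theorem}

The first inequality in \eqref{eq:main} for $K=G_1$ is the theorem of \cite{CdR}. On the sphere we obtain a complete answer, which is proved in Section \ref{sec:sphere}.

\begin{theorem}\label{thm:sphere}
Let $n\geq2$ and $s>-2$. There are constants $c,C>0$, depending only on $n$ and $s$, such that every minimizer of $E_{K_s}$ on $\S^n$ with $N\geq2$ points satisfies \eqref{eq:main}. If $-2<s<n-1$, then \eqref{eq:partition} holds as well.
\end{theorem}

\begin{remark}
The condition $s>-2$ is necessary. For $s\leq-2$ we have
\[
\sum_{i\neq j}\|x_i-x_j\|^{-s}\leq2^{-s-2}\sum_{i,j}\|x_i-x_j\|^2\leq2^{-s-1}N^2,
\]
with equality when $N$ is even and half of the points lie at each of two antipodes. Both bounds in \eqref{eq:main} fail for these minimizers.
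\end{remark}

\begin{remark}
By \eqref{eq:partition}, the empirical measure is within $CN^{-1/n}$ of $V^{-1}\vol$ in the Wasserstein distance $W_\infty$. For $G_1$, Steinerberger \cite{Ste} proved this bound for $W_2$, with an extra factor $\sqrt{\log N}$ when $n=2$. Also, a set $A_i$ that meets both $B(x,r)$ and its complement lies in a shell of width $CN^{-1/n}$ around the sphere of radius $r$. Hence
\[
\Big|\#\{j:x_j\in B(x,r)\}-\frac NV\vol B(x,r)\Big|\leq C(1+N^{1/n}r)^{n-1}.
\]
In particular, the spherical cap discrepancy of minimal Riesz energy points is $O(N^{-1/n})$ for $-2<s<n-1$. For the logarithmic energy on $\S^2$ this is $O(N^{-1/2})$, to be compared with the bound $O(N^{-1/3})$ of Wolff and of Marzo and Mas \cite{MM}.
\end{remark}

\begin{remark}
Our constants come from a compactness argument, so we do not improve the explicit constants given in \cite{CdR} for rank one symmetric spaces. We do not know what happens for $G_\alpha$ when $\alpha\geq n/2+1$.
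\end{remark}

\section{Heat smoothing and the local density of minimal energy points}\label{sec:density}

In this section we prove Theorem \ref{thm:density}. We fix $K$ and $\beta$, and normalize $a(0)=1$. Constants $c,C$ never depend on $N$ or on the configuration. We put
\[
\tau=N^{-2/n},\qquad\mu=\sum_{j=1}^N\delta_{x_j},\qquad\nu=\mu-\frac NV\vol .
\]

We will use the following standard facts about the heat kernel (see \cite[Ch.~2]{BGV}, \cite{LY}, \cite{Lud}). For $t$ in a bounded interval $(0,t_1]$,
\begin{equation}\label{eq:gauss}
p_t(x,y)\geq ct^{-n/2}e^{-Cd(x,y)^2/t},\qquad|\nabla_x^j\nabla_y^lp_t(x,y)|\leq Ct^{-(n+j+l)/2}e^{-cd(x,y)^2/t}.
\end{equation}
As $t\to\infty$, all derivatives of $q_t$ are $O(e^{-\lambda_1t})$. Consequently, for every $\Lambda'<\lambda_1$, all $t>0$ and all $f$ with $\int f=0$,
\begin{equation}\label{eq:gap}
|\nabla_x^j\nabla_y^lq_t|\leq Ct^{-(n+j+l)/2}e^{-\Lambda't},\qquad\|\nabla^jP_tf\|_\infty\leq Ct^{-j/2}e^{-\Lambda't}\|f\|_\infty .
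\end{equation}
We always take $\Lambda'>\Lambda$. Finally, if $t_k\to0$, then the heat kernels of $g/t_k$, in normal coordinates around any points $z_k$, converge to the Euclidean heat kernel locally uniformly on $(0,\infty)\times\R^n\times\R^n$.

\begin{definition}
A number $T>0$ is a \emph{regular scale} for $\omega_N$ if $\|P_t\nu\|_\infty\leq\frac NV(T/t)^\beta$ for all $t\geq T/2$.
\end{definition}

\begin{lemma}\label{lem:regular}
Let $T\leq T^*$ be a regular scale. With constants that may depend on $T^*$:
\begin{enumerate}
\item $\mu(B(x,r))\leq CNr^n$ for all $x\in\M$ and $r\geq\sqrt T$.
\item Every ball of radius $C\sqrt T$ contains a point of $\omega_N$.
\item $\|\nabla^jP_t\nu\|_\infty\leq CNT^\beta t^{-\beta-j/2}e^{-\Lambda't}$ for $t\geq T$ and $0\leq j\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t=2^{1/\beta}T$ we have $\frac N{2V}\leq P_t\mu\leq\frac{3N}{2V}$. The upper bound and \eqref{eq:gauss} give (1) for $r=\sqrt T$, and larger balls are covered by $C(r/\sqrt T)^n$ balls of this radius. If $L$ is a positive integer and $\mu(B(x,L\sqrt T))=0$, then (1) and \eqref{eq:gauss} give $P_t\mu(x)\leq CN\sum_{j\geq L}j^ne^{-cj^2}$. So $L$ is bounded, which is (2). For (3), write $P_t\nu=P_{t-t'}P_{t'}\nu$ with $t'=\min\{t/2,T^*\}\geq T/2$, and apply \eqref{eq:gap} with a slightly larger $\Lambda'$.
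\end{proof}

The next lemma proves the desired decay at macroscopic scales.

\begin{lemma}\label{lem:macro}
For every $t_0>0$ there is a constant $C$ such that every stable configuration satisfies $\|P_t\nu\|_\infty\leq CN(\tau/t)^\beta$ for $t\geq t_0$.
\end{lemma}

\begin{proof}
For $t\leq\tau$ we use $q_t\geq-V^{-1}$. For $t\geq\tau$, since $q_t$ is positive semidefinite and $\beta<n/2$,
\[
\sum_{i\neq j}q_t(x_i,x_j)\geq-\sum_iq_t(x_i,x_i)\geq-CNt^{-n/2}e^{-\Lambda't}\geq-CN^2\tau^\beta t^{-\beta}e^{-\Lambda't}.
\]
Integrating against $w$ and using $\beta<\alpha$, we get $E_K(\omega_N)\geq-CN^2\tau^\beta$. Let $U=\sum_jK(\cdot,x_j)$. By stability,
\[
(N-1)U(x)=\sum_iU_i(x)\geq\sum_iU_i(x_i)=E_K(\omega_N).
\]
Thus $U\geq-CN\tau^\beta$, and since $\int U=0$ it follows that $\|U\|_{L^1}\leq CN\tau^\beta$.

Let $(\phi_k)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_k$. For $k\geq1$,
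\[
\int U\phi_k=\Big(\int_0^\infty w(t)e^{-\lambda_kt}dt\Big)\int\phi_k\,d\nu,
\]
and the first factor is at least $c\lambda_k^{-\alpha}$. Hence
\[
\|P_t\nu\|_\infty\leq CN\tau^\beta\sum_{k\geq1}\lambda_k^\alpha e^{-\lambda_kt}\|\phi_k\|_\infty^2 .
\]
By Weyl's law and the polynomial growth of $\|\phi_k\|_\infty$, the sum is $O(e^{-\lambda_1t})$ for $t\geq t_0$.
\end{proof}

We now come to the Liouville theorem. On $\R^n$ we keep the notations $\Delta\geq0$ and $P_t$. Let $\mathcal S_0$ be the space of Schwartz functions $\psi$ with $\hat\psi\in C_c^\infty(\R^n\setminus\{0\})$, and let
\[
\psi_\alpha=\int_0^\infty t^{\alpha-1}P_t\psi\,dt,\qquad\text{so that}\quad\hat\psi_\alpha(\xi)=\Gamma(\alpha)|\xi|^{-2\alpha}\hat\psi(\xi).
\]
The map $\psi\mapsto\psi_\alpha$ is a bijection of $\mathcal S_0$. A tempered distribution $f$ with $\psi*f=0$ for all $\psi\in\mathcal S_0$ is a polynomial. We call a measure or function on $\R^n$ \emph{translation bounded} if its total variation on unit balls is uniformly bounded.

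\begin{proposition}\label{prop:liouville}
Let $\alpha,\rho,\delta>0$. Let $\mu$ be a translation bounded positive measure on $\R^n$, and suppose that $\nu=\mu-\rho\,dx$ satisfies $\|P_t\nu\|_\infty\to0$ as $t\to\infty$. Let
\[
u=\int_0^\delta t^{\alpha-1}P_t\mu\,dt+H,
\]
with $H$ continuous. Assume that $u$ is translation bounded, that $\psi*u=\psi_\alpha*\nu$ for all $\psi\in\mathcal S_0$, and that
\[
u\geq0\ \text{ almost everywhere},\qquad u\leq0\ \text{ on }\supp\mu .
\]
Then $\nu=0$.
\end{proposition}

Formally, $\int u\,d\nu$ is nonnegative because it is an energy, while it is at most $-\rho\int u$ by the last hypothesis. The proof localizes this observation.

\begin{proof}
\emph{Step 1: a dilation.} For $r\geq1$, let $\mu^r(E)=r^{-n}\mu(rE)$ and $\nu^r=\mu^r-\rho\,dx$. The hypotheses hold for $\mu^r$ and $r^{-2\alpha}u(rx)$ with the same $\rho$, and $\mu^r$ is translation bounded uniformly in $r$. If $\phi\in C^1$ is supported in a unit ball, then
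\[
\Big|\int\phi\,d\nu^r\Big|\leq\|\phi\|_{L^1}\|P_{1/r}\nu^r\|_\infty+\int|\phi-P_{1/r}\phi|\,d|\nu^r|\leq C\big(\|P_r\nu\|_\infty+r^{-1/2}\big)\|\phi\|_{C^1}.
\]
So, given any $\eps>0$, we may assume that
\begin{equation}\label{eq:small}
\Big|\int\phi\,d\nu\Big|\leq\eps\|\phi\|_{C^1}\quad\text{for all }\phi\in C^1\text{ supported in a unit ball}.
\end{equation}
We will choose $\eps$ in terms of $n,\alpha,\rho$ only.

\emph{Step 2: a decomposition of $u$.} Fix an integer $m>n+\alpha$, let $b=\Gamma(m)/\Gamma(m-\alpha)$, and define
\[
J=b\int_0^1t^{\alpha-1}(1+t\Delta)^{-m}dt,\qquad\hat\Phi(\xi)=\frac b{\Gamma(\alpha)}\int_{|\xi|^2}^\infty t^{\alpha-1}(1+t)^{-m}dt.
\]
Then $\hat\Phi(0)=1$, and $J$ has the multiplier $\Gamma(\alpha)|\xi|^{-2\alpha}(1-\hat\Phi(\xi))$. Near the origin $1-\hat\Phi$ equals $|\xi|^{2\alpha}$ times a smooth function, and away from the origin $\hat\Phi$ is a symbol of order $2\alpha-2m<-n-1$. Therefore $\Phi$ is an even $C^1$ function with
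\begin{equation}\label{eq:Phi}
|\Phi(x)|+|\nabla\Phi(x)|\leq C(1+|x|)^{-n-2\alpha}.
\end{equation}
In particular $\Phi*u$ is bounded and continuous. From $(1+t\Delta)^{-m}=\Gamma(m)^{-1}\int_0^\infty r^{m-1}e^{-r}P_{tr}\,dr$ we get
\[
J=\int_0^\infty t^{\alpha-1}\chi(t)P_t\,dt,\qquad\chi(t)=\frac1{\Gamma(m-\alpha)}\int_t^\infty r^{m-\alpha-1}e^{-r}dr .
\]
So $J$ has a positive integrable kernel. Since $1-\chi(t)=O(t^{m-\alpha})$ and $P_t\mu\leq C(1+t^{-n/2})$, the function $u$ is everywhere the sum of $J\nu$ and a continuous function. Write
\[
u=J\nu+\Phi*u+D,
\]
with $D$ continuous and translation bounded. Comparing multipliers gives $\psi*D=0$ for $\psi\in\mathcal S_0$, so $D$ is constant. As $t\to\infty$, the function $P_tu$ stays bounded, while $\nabla P_tu$ and $P_t\nu$ tend to zero uniformly. Hence $D=P_tu-\Phi*P_tu-JP_t\nu\to0$, and
\begin{equation}\label{eq:decomp}
u=J\nu+\Phi*u\qquad\text{at every point of }\R^n.
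\end{equation}

\emph{Step 3: weighted positivity.} Let $\eta(x)=(1+|x|^2/R^2)^{-n/2-\alpha}$ with $R\geq1$, so that $|\nabla^j\eta|\leq CR^{-1}\eta$ for $1\leq j\leq m$. For $0<t\leq1$ let $v=(1+t\Delta)^{-m}\nu$. Since $m>n$, the derivatives of $v$ up to order $m$ are bounded and continuous. Testing $\nu=(1+t\Delta)^mv$ against $\eta v$, and using Leibniz's rule, the Cauchy--Schwarz inequality and $t\leq 1$, we obtain
\[
\int\eta v\,d\nu=\sum_{j=0}^m\binom mjt^j\int\langle\nabla^j(\eta v),\nabla^jv\rangle\geq\Big(1-\frac CR\Big)\sum_{j=0}^m\binom mjt^j\int\eta|\nabla^jv|^2 .
\]
We fix $R$, depending only on $n$ and $\alpha$, so that the right-hand side is nonnegative. By \eqref{eq:decomp} and the hypothesis on $\supp\mu$, the function $J\mu$ is bounded on $\supp\mu$. Hence $\int\eta\,J|\nu|\,d|\nu|<\infty$, and Fubini's theorem gives
\begin{equation}\label{eq:positive}
\int\eta\,J\nu\,d\nu\geq0.
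\end{equation}

\emph{Step 4: conclusion.} By a partition of unity, \eqref{eq:small} and \eqref{eq:Phi},
\[
|\Phi*(\eta\nu)(x)|\leq C\eps\int(1+|x-y|)^{-n-2\alpha}\eta(y)\,dy\leq C_1\eps\,\eta(x),
\]
where $C_1$ depends only on $n$ and $\alpha$. The sign conditions on $u$, \eqref{eq:decomp} and \eqref{eq:positive} now yield
\[
-\rho\int\eta u\,dx\geq\int\eta u\,d\nu\geq\int\eta\,(\Phi*u)\,d\nu=\int u\,\Phi*(\eta\nu)\,dx\geq-C_1\eps\int\eta u\,dx.
\]
The integral $\int\eta u\,dx$ is finite, so choosing $\eps<\rho/C_1$ gives $u=0$ almost everywhere. Then $\psi_\alpha*\nu=0$ for all $\psi\in\mathcal S_0$, and $\nu$ is a translation bounded polynomial, hence a constant. Since $P_t\nu\to0$, this constant is zero.
\end{proof}

To prove Theorem \ref{thm:density} we blow up at the worst point and scale, as in Simon's proof of the Schauder estimates \cite{Sim}. We will use the following observation twice.

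\begin{remark}\label{rmk:gradient}
Suppose that on a geodesic ball $B(y,1)$ of uniformly controlled geometry we have $|\nabla^2\Psi|\leq C$ and $\Psi(y)\leq\Psi+S$ almost everywhere, where $\int_{B(y,1)}|S|\leq C$. Then $|\nabla\Psi(y)|\leq C'$. Indeed, Taylor's formula gives $-\langle\nabla\Psi(y),v\rangle\leq S(\exp_yv)+C$ for almost all $|v|<1$, and it suffices to integrate over the half ball where the left-hand side is positive.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:density}]
\emph{Step 1: the worst scale.} For a given configuration, the function
\[
T\mapsto\sup_{t\geq T/2}(t/T)^\beta\|P_t\nu\|_\infty
\]
decreases continuously from $\infty$ to $0$. The $T$ at which it equals $N/V$ is the least regular scale, and all larger scales are regular. The supremum is attained, since $P_t\nu$ decays exponentially. We must show that this $T$ is $O(\tau)$.

Suppose instead that there are stable configurations, with $N_k$ points and least regular scales $T_k$, such that
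\[
\kappa_k:=V(\tau_k/T_k)^{n/2}\to0,\qquad \tau_k=N_k^{-2/n}.
\]
Choose $t_k\geq T_k/2$ and $z_k\in\M$ with $|P_{t_k}\nu(z_k)|=\frac{N_k}V(T_k/t_k)^\beta$. If $t_k\geq t_0>0$ along a subsequence, Lemma \ref{lem:macro} gives $T_k\leq C\tau_k$, which is false. Thus $t_k\to0$, and also $T_k\to0$.

\emph{Step 2: rescaling.} From now on $d$, $\vol$, $\nabla$, $P_t$, $p_t$ and $q_t$ refer to the metric $g/t_k$. The bounds \eqref{eq:gauss} hold with the same constants, and \eqref{eq:gap} holds with $e^{-\Lambda't_kt}$ in place of $e^{-\Lambda't}$. Put
\[
\delta_k=\frac{T_k}{t_k}\in(0,2],\quad\eps_k=\kappa_k\delta_k^{n/2-\beta},\quad\mu_k=\eps_k\sum_j\delta_{x_j},\quad\nu_k=\mu_k-\delta_k^{-\beta}\vol,
\]
and $w_k(t)=t^{\alpha-1}a(t_kt)$. Then $\nu_k$ has total mass zero, and
\begin{equation}\label{eq:normalized}
\|P_t\nu_k\|_\infty\leq t^{-\beta}\quad(t\geq\delta_k/2),\qquad|P_1\nu_k(z_k)|=1 .
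\end{equation}
Since $\beta<n/2$, we have $\eps_k\to0$ and $\eps_kt^{-n/2}\leq\kappa_kt^{-\beta}$ for $t\geq\delta_k$. By Lemma \ref{lem:regular}(3) and \eqref{eq:gap}, for $t\geq\delta_k$ and $j,l\leq3$,
\begin{equation}\label{eq:bounds}
\begin{aligned}
w_k(t)\|\nabla^jP_t\nu_k\|_\infty&\leq Ct^{\alpha-1-\beta-j/2},\\
\eps_kw_k(t)|\nabla_x^j\nabla_y^lq_t|&\leq C\kappa_kt^{\alpha-1-\beta-(j+l)/2}.
\end{aligned}
\end{equation}
By Lemma \ref{lem:regular}(1), $\mu_k(B(y,r))\leq C\delta_k^{-\beta}r^n$ for $r\geq\sqrt{\delta_k}$. Together with \eqref{eq:gauss} this gives
\begin{equation}\label{eq:near}
\int_{B(y,1)}\int_0^\theta w_k(t)P_t\mu_k\,dt\,d\!\vol\leq C\delta_k^{-\beta}\theta^\alpha\qquad(y\in\M,\ 0<\theta\leq\delta_k).
\end{equation}

\emph{Step 3: the stability condition.} Define
\[
S_k=\int_0^{\delta_k}w_k(t)P_t\mu_k\,dt,\qquad H_k(x)=\int_{\delta_k}^\infty w_k(t)\Big(P_t\nu_k(x)-\frac{\eps_k}2q_t(x,x)\Big)dt,
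\]
and let $S_{k,i}$ be $S_k$ with the $i$th point removed from $\mu_k$. Thus $0\leq S_{k,i}\leq S_k$. The function $U_i$ is a positive multiple of $\int_0^\infty w_k(t)(P_t\nu_k-\eps_kq_t(\cdot,x_i))\,dt$. Hence $U_i(x_i)\leq U_i(x)$ implies
\[
S_{k,i}(x_i)+H_k(x_i)\leq S_k(x)+H_k(x)+\frac{\eps_k}2\int_{\delta_k}^\infty w_k(t)\big[q_t(x,x)+q_t(x_i,x_i)-2q_t(x,x_i)\big]dt .
\]
If $\gamma$ is a minimizing geodesic from $x_i$ to $x$, the bracket is the double integral of $\partial_r\partial_{r'}q_t(\gamma(r),\gamma(r'))$. So by \eqref{eq:bounds} the last term is at most
\[
C\kappa_k\int_0^\infty t^{\alpha-1-\beta}\min\{1,d(x,x_i)^2/t\}\,dt.
\]
This integral converges because $0<\alpha-\beta<1$, and we obtain
\begin{equation}\label{eq:stability}
S_{k,i}(x_i)+H_k(x_i)\leq S_k(x)+H_k(x)+C\kappa_k\,d(x,x_i)^{2(\alpha-\beta)}.
\end{equation}

\emph{Step 4: compactness.} Write $H_k=H_k'+H_k''$, where the integrals are taken over $[\delta_k,2]$ and $[2,\infty)$ respectively. By \eqref{eq:bounds} and $\beta<\alpha$, the functions $H_k'$ are uniformly bounded and equicontinuous. By \eqref{eq:bounds} and $\beta>\alpha-1$, the derivatives $\nabla^2H_k''$ and $\nabla^3H_k''$ are uniformly bounded. By Lemma \ref{lem:regular}(2), there is a point $y_k$ of the configuration at bounded distance from $z_k$. Now \eqref{eq:stability}, \eqref{eq:near} and Remark \ref{rmk:gradient} show that $\nabla H_k''(y_k)$ is bounded, hence so is $\nabla H_k''(z_k)$. Subtracting a constant, which does not affect \eqref{eq:stability}, we may assume $H_k''(z_k)=0$.

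We use normal coordinates around $z_k$ and pass to a subsequence along which $\delta_k\to\delta\in[0,2]$. By Lemma \ref{lem:regular}(3), the heat equation and the Arzel\`a--Ascoli theorem, we may assume that $P_t\nu_k\to f_t$ in $C^2_{\rm loc}(\R^n)$ for every $t>\delta$, with $|f_t|\leq t^{-\beta}$. We may also assume that $H_k''\to H''$ in $C^2_{\rm loc}$. By \eqref{eq:bounds} and dominated convergence, $H_k\to H$ locally uniformly, where
\[
H=\int_\delta^2t^{\alpha-1}f_t\,dt+H'',\qquad\nabla^2H''=\int_2^\infty t^{\alpha-1}\nabla^2f_t\,dt .
\]
Every element of $\mathcal S_0$ is the Laplacian of another one, so
\begin{equation}\label{eq:H}
\psi*H=\int_\delta^\infty t^{\alpha-1}\psi*f_t\,dt\qquad(\psi\in\mathcal S_0).
\end{equation}

\emph{Step 5: the case $\delta=0$.} By \eqref{eq:near} and $\beta<\alpha$, we have $S_k\to0$ in $L^1_{\rm loc}$. By Lemma \ref{lem:regular}(2), every $y\in\R^n$ is a limit of points of the configurations. So \eqref{eq:stability} gives $H(y)\leq H(x)$ for almost every $x$, and the continuous function $H$ is constant. The convergence of the heat kernels and \eqref{eq:gauss} give $f_{t+t'}=P_{t'}f_t$. Applying \eqref{eq:H} to $P_1\psi$, we get $\psi_\alpha*f_1=0$ for all $\psi\in\mathcal S_0$. Thus $f_1$ is a bounded polynomial, hence a constant, and $f_t=f_1$ for $t\geq 1$. As $|f_t|\leq t^{-\beta}$, this constant is zero. But $|f_1(0)|=1$ by \eqref{eq:normalized}, a contradiction.

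\emph{Step 6: the case $\delta>0$.} Along a further subsequence, $\mu_k$ converges vaguely to a translation bounded measure $\mu_\infty$. Let $\nu_\infty=\mu_\infty-\delta^{-\beta}dx$. By the convergence of the heat kernels and \eqref{eq:gauss}, $P_t\nu_k\to P_t\nu_\infty$ locally uniformly for every $t>0$. In particular $f_t=P_t\nu_\infty$ for $t>\delta$, and $|P_1\nu_\infty(0)|=1$. By \eqref{eq:near},
\[
S_k\to S:=\int_0^\delta t^{\alpha-1}P_t\mu_\infty\,dt\quad\text{in }L^1_{\rm loc},
\]
and $S$ is translation bounded.

Let $y\in\supp\mu_\infty$. There are points $x_{i_k}$ of the configurations converging to $y$. Restricting the integral defining $S_{k,i_k}$ to $t\geq\theta$, using $\eps_k\to0$, and then letting $\theta\to0$, we find $\liminf S_{k,i_k}(x_{i_k})\geq S(y)$. So \eqref{eq:stability} gives
\[
(S+H)(y)\leq\ell:=\operatorname*{ess\,inf}_{\R^n}(S+H)\qquad(y\in\supp\mu_\infty).
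\]
The proof of Lemma \ref{lem:regular}(2) shows that $\supp\mu_\infty$ meets every ball of some fixed radius. In particular $\ell$ is finite. The function $u=S+H-\ell$ is nonnegative almost everywhere and nonpositive on $\supp\mu_\infty$.

Since $\delta>0$, the Hessian of $H$ is bounded. For $y\in\supp\mu_\infty$ we have $H(y)\leq\ell\leq H+S$ almost everywhere, so $|\nabla H(y)|\leq C$ by Remark \ref{rmk:gradient}. Taylor's formula now gives $H\leq\ell+C$ on all of $\R^n$. Thus $0\leq u\leq S+C$ almost everywhere, and $u$ is translation bounded. Finally, \eqref{eq:H} gives $\psi*u=\psi_\alpha*\nu_\infty$ for $\psi\in\mathcal S_0$. By Proposition \ref{prop:liouville}, $\nu_\infty=0$. This contradicts $|P_1\nu_\infty(0)|=1$.
\end{proof}

\section{Separation distance in the general case}\label{sec:general}

We return to the original metric and prove Theorem \ref{thm:general}. Throughout this section $\omega_N$ is stable, $\beta$ satisfies \eqref{eq:beta}, and $T=C_0N^{-2/n}$ is the regular scale given by Theorem \ref{thm:density}. Lemma \ref{lem:regular} applies with $T^*=C_0$.

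We begin with the separation distance. For $\alpha>1$ we use a second derivative test at $x_i$, as in \cite{DM}. The gain comes from the cancellation that Theorem \ref{thm:density} provides at all larger scales.

\begin{proposition}\label{prop:sep}
We have $\dsep(\omega_N)\geq cN^{-1/n}$.
\end{proposition}

\begin{proof}
Fix $i\neq j$, and let $\mu_i=\mu-\delta_{x_i}$ and $\nu_i=\mu_i-\frac{N-1}V\vol$. Then $U_i=\int_0^\infty w(t)P_t\nu_i\,dt$, and $U_i(x_i)$ is finite because it is the minimum of an integrable function. For $t\geq T$ we have $t^{-n/2}\leq CNT^\beta t^{-\beta}$. So Lemma \ref{lem:regular}(3) and \eqref{eq:gap} give
\begin{equation}\label{eq:nui}
\|\nabla^lP_t\nu_i\|_\infty\leq CNT^\beta t^{-\beta-l/2}e^{-\Lambda't}\qquad(t\geq T,\ l\leq2).
\end{equation}
By stability, for every $\sigma>0$,
\begin{equation}\label{eq:average}
0\geq U_i(x_i)-P_\sigma U_i(x_i)=\int_0^\infty w(t)(P_t\nu_i-P_{t+\sigma}\nu_i)(x_i)\,dt .
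\end{equation}
We claim that there are $\gamma\leq n/2$ and $T'\in[cT,T]$ such that
\begin{equation}\label{eq:claim}
\int_0^{T'}t^{\gamma-1}p_t(x_i,x_j)\,dt\leq CNT^\gamma .
\end{equation}

Suppose first that $\alpha\leq1$, and take $\sigma=T$. For $t\geq T$, the heat equation and \eqref{eq:nui} bound the integrand in \eqref{eq:average} by $CNT^{\beta+1}t^{\alpha-2-\beta}$ in absolute value. This range contributes $O(NT^\alpha)$. For $t\leq T$,
\[
(P_t\nu_i-P_{t+T}\nu_i)(x_i)=(P_t\mu_i-P_{t+T}\mu_i)(x_i)\geq p_t(x_i,x_j)-2N/V .
\]
This proves \eqref{eq:claim} with $\gamma=\alpha\leq n/2$ and $T'=T$.

Now suppose that $\alpha>1$. Choose $t^*>0$ such that $w'(t)\geq ct^{\alpha-2}$ on $(0,t^*]$, and let $T'=\min\{T,t^*\}$. If $T'<T$ then $N$ is bounded, so \eqref{eq:nui} holds for $t\geq T'$ in all cases. Extend $w$ by zero to $t\leq0$. For $\sigma\leq T'/2$ put $w_\sigma(t)=(w(t)-w(t-\sigma))/\sigma$. Then \eqref{eq:average} reads
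\[
\int_0^\infty w_\sigma(t)P_t\nu_i(x_i)\,dt\leq0 .
\]
For $t\geq T'$ we have $|w_\sigma(t)|\leq Ct^{\alpha-2}e^{\Lambda't}$. By \eqref{eq:nui} and $\beta>\alpha-1$, this range contributes $O(NT^{\alpha-1})$. On $(0,T']$ we have $w_\sigma\geq0$ and $P_t\nu_i(x_i)\geq p_t(x_i,x_j)-N/V$, while $\int_0^{T'}w_\sigma\leq w(T')\leq CT^{\alpha-1}$. Hence
\[
\int_0^{T'}w_\sigma(t)p_t(x_i,x_j)\,dt\leq CNT^{\alpha-1}.
\]
Letting $\sigma\to0$, Fatou's lemma gives \eqref{eq:claim} with $\gamma=\alpha-1<n/2$.

To finish, suppose $r=d(x_i,x_j)<\sqrt{T'}$. By \eqref{eq:gauss} and $\gamma\leq n/2$, the left-hand side of \eqref{eq:claim} is at least
\[
c\int_{r^2}^{T'}t^{\gamma-1-n/2}dt\geq cT^{\gamma-n/2}\log(T'/r^2).
\]
Since $NT^{n/2}=C_0^{n/2}$, the logarithm is bounded, and $r\geq c\sqrt T$.
\end{proof}

The partition comes from Hall's condition. Deducing this condition from a bounded vector field with divergence $P_T\nu$ follows ideas of Laczkovich \cite{Lac} and of Sodin and Tsirelson \cite{ST}.

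\begin{proposition}\label{prop:hall}
If $\alpha>1/2$, there is a constant $L$ such that every nonempty $I\subset\{1,\dots,N\}$ satisfies
\[
\#I\leq\frac NV\vol\Big(\bigcup_{i\in I}B(x_i,4L\sqrt T)\Big).
\]
\end{proposition}

\begin{proof}
Since $n\geq2$, we may take $\beta>1/2$. By Lemma \ref{lem:regular}(3), the vector field $\Xi=\int_T^\infty\nabla P_t\nu\,dt$ satisfies $\|\Xi\|_\infty\leq CN\sqrt T$. By the heat equation, $P_T\nu=-\operatorname{div}\Xi$.

Let $r=L\sqrt T$ with $L\geq1$, and let $Y$ be the complement of the union of open balls in the statement. We may assume $Y\neq\emptyset$. Define
\[
\phi=\min\{1,(d(\cdot,Y)-r)_+/r\},\qquad Z=\{r\leq d(\cdot,Y)\leq2r\},
\]
and let $z_1,\dots,z_k$ be a maximal $5r$--separated subset of $Z$. On a shortest geodesic from $z_l$ to $Y$, take the point at distance $r/2$ from $Y$. The balls of radius $r/2$ around these $k$ points are disjoint and lie in $\M\setminus Y$, and $\phi$ vanishes on them. Hence
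\begin{equation}\label{eq:gain}
\int\phi\,d\!\vol\leq\vol(\M\setminus Y)-ckr^n .
\end{equation}

The function $\phi$ is $r^{-1}$--Lipschitz and is constant on every ball that misses $Z$. So \eqref{eq:gauss} gives
\[
|\phi-P_T\phi|(x)\leq CL^{-1}e^{-cd(x,Z)^2/T}.
\]
The balls $B(z_l,5r)$ cover $Z$. Using Lemma \ref{lem:regular}(1), we get
\[
\Big|\int\phi\,d\nu\Big|\leq\int|\phi-P_T\phi|\,d|\nu|+\|\Xi\|_\infty\|\nabla\phi\|_{L^1}\leq CL^{-1}Nkr^n .
\]
Since $\phi(x_i)=1$ for $i\in I$, we have $\#I\leq\frac NV\int\phi\,d\!\vol+CL^{-1}Nkr^n$. For $L$ large, \eqref{eq:gain} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The two bounds in \eqref{eq:main} are Proposition \ref{prop:sep} and Lemma \ref{lem:regular}(2). The marriage theorem for non-atomic measures \cite{BV} states that measurable sets $B_1,\dots,B_N$ contain pairwise disjoint subsets of measures $a_1,\dots,a_N$ as soon as $\vol(\bigcup_{i\in I}B_i)\geq\sum_{i\in I}a_i$ for all $I$. By Proposition \ref{prop:hall} it applies to $B_i=B(x_i,4L\sqrt T)$ and $a_i=V/N$. The resulting sets exhaust $\M$ up to a null set, which we distribute among them using the fact that the $B_i$ may be enlarged to cover $\M$. This gives \eqref{eq:partition}.
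\end{proof}

\section{Separation distance for spheres}\label{sec:sphere}

In this last section $\M=\S^n$ and we prove Theorem \ref{thm:sphere}. The range $-2<s<n$ reduces to the general case.

\begin{lemma}\label{lem:riesz}
For $-2<s<n$, the kernel $K_s$ differs by a constant from an admissible kernel of order $\alpha=(n-s)/2$.
\end{lemma}

\begin{proof}
Spherical harmonics of degree $k$ have Laplace eigenvalue $k(k+n-1)$; in particular $\lambda_1=n$. By the Funk--Hecke formula (see \cite{BHS}), $K_s$ acts on those of degree $k\geq1$ as multiplication by $c_{n,s}\Gamma(k+s/2)/\Gamma(k+n-s/2)$, with $c_{n,s}>0$. Put $B=k+(n-1)/2$. Euler's beta integral gives
\[
\frac{\Gamma(k+s/2)}{\Gamma(k+n-s/2)}=\frac1{\Gamma(2\alpha)}\int_0^\infty e^{-rB}\big(2\sinh(r/2)\big)^{2\alpha-1}dr .
\]
We insert the subordination formula
\[
e^{-rB}=\int_0^\infty\frac r{2\sqrt\pi\,t^{3/2}}e^{-r^2/4t}e^{-tB^2}dt,\qquad B^2=k(k+n-1)+\frac{(n-1)^2}4,
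\]
and substitute $r=2u\sqrt t$. The eigenvalue of $K_s$ becomes $\int_0^\infty t^{\alpha-1}a(t)e^{-k(k+n-1)t}dt$, where
\[
a(t)=c\,e^{-(n-1)^2t/4}\int_0^\infty u^{2\alpha}e^{-u^2}h(u^2t)^{2\alpha-1}du,\qquad h(y)=\frac{\sinh\sqrt y}{\sqrt y}.
\]
The function $h$ is smooth on $[0,\infty)$, with $1\leq h(y)\leq e^{\sqrt y}$ and $0\leq h'\leq h$. So $a$ is positive and $C^1$ on $[0,\infty)$. With $b=\max\{\alpha-\frac12,0\}$, completing the square gives
\[
a(t)+|a'(t)|\leq C(1+t)^{C}e^{(b^2-(n-1)^2/4)t}.
\]
Since $s>-2$, we have $b<(n+1)/2$, and therefore $b^2-(n-1)^2/4<n=\lambda_1$. Thus $a$ defines an admissible kernel that has the same eigenvalues as $K_s$ for $k\geq1$. Both kernels are continuous with values in $(-\infty,\infty]$, so they differ by the same constant everywhere.
\end{proof}

The critical exponent $s=n$ corresponds to $\alpha=0$ and needs a separate argument. As in \cite{Dah,KSS,HRSV}, we evaluate the potential slightly off the sphere. We then locate a point of controlled density by looking at where this potential is extremal.

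\begin{proposition}\label{prop:critical}
Minimizers of $E_{K_n}$ on $\S^n$ satisfy \eqref{eq:main}.
\end{proposition}

\begin{proof}
In this proof distances are Euclidean. For $\rho\geq0$, let
\[
k_\rho(x,y)=(\|x-y\|^2+\rho^2)^{-n/2},\qquad F_\rho(x)=\sum_jk_\rho(x,x_j),\qquad U_i(x)=\sum_{j\neq i}k_0(x,x_j).
\]
For $\rho>0$, let $I_\rho$ be the mean of $F_\rho$ over $\S^n$, let $W_\rho=F_\rho-I_\rho$, and let
\[
Q_\rho(x)=-\frac\rho n\,\partial_\rho F_\rho(x)=\rho^2\sum_j(\|x-x_j\|^2+\rho^2)^{-n/2-1}.
\]
For $0<\rho\leq2$, the following facts are immediate from the formulas.
\begin{enumerate}
\item[(a)] The mean $\bar Q_\rho$ of $Q_\rho$ lies between $cN$ and $CN$. Hence $I_\rho-I_{\rho'}\geq cN\log(\rho'/\rho)$ for $\rho\leq\rho'\leq2$.
\item[(b)] $|\nabla^2F_\rho|\leq C\rho^{-2}Q_\rho$, and $Q_\rho(y)\leq CQ_\rho(x)$ if $\|x-y\|\leq\rho$.
\item[(c)] If $y$ is at distance at least $c_1\rho$ from all the $x_j$, then $F_0(y)\leq F_\rho(y)+C(c_1)Q_\rho(y)$.
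\end{enumerate}
Put $\rho_0=N^{-1/n}$, and write $F,I,W,Q$ for the above quantities at $\rho=\rho_0$. Let $x_-$ and $x_+$ be a minimum point and a maximum point of $W$.

\emph{Step 1: a maximum principle.} With $v=1+\rho^2/2$ we have $k_\rho=(2v-2\langle x,y\rangle)^{-n/2}$. Using $-\Delta f(z)=(1-z^2)f''(z)-nzf'(z)$ for $z=\langle x,y\rangle$, a direct computation gives
\[
-\Delta_xk_\rho+\partial_v\big((v^2-1)\partial_vk_\rho\big)-\frac{n(n-2)}4k_\rho=0 .
\]
So $W_\rho(x)$ solves this equation too. The equation is elliptic for $v>1$, and its zeroth order coefficient is nonpositive. Moreover $W_\rho\to0$ as $\rho\to\infty$, and $W(x_-)\leq0\leq W(x_+)$. By the maximum principle,
\begin{equation}\label{eq:maxprinciple}
W(x_-)\leq W_\rho(x)\leq W(x_+)\qquad(x\in\S^n,\ \rho\geq\rho_0).
\end{equation}
Hence at $\rho=\rho_0$ we have $\partial_\rho W_\rho(x_-)\geq0\geq\partial_\rho W_\rho(x_+)$. By (a), this means that
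\begin{equation}\label{eq:Q}
Q(x_-)\leq CN,\qquad Q(x_+)\geq cN .
\end{equation}

\emph{Step 2: a lower bound for $W$.} The kernel $k_{\rho_0}$ is a power series in $\langle x,y\rangle$ with positive coefficients, so it is positive definite and $\sum_{i,j}k_{\rho_0}(x_i,x_j)\geq NI$. Since $k_0\geq k_{\rho_0}$ and $k_{\rho_0}(x,x)=N$, we get $\sum_iU_i(x_i)\geq NI-N^2$. Each $x_i$ minimizes $U_i$, so
\begin{equation}\label{eq:F0}
F_0(x)\geq\max_iU_i(x_i)\geq I-N\qquad(x\in\S^n).
\end{equation}
By \eqref{eq:Q}, the number of points $x_j$ within distance $2\rho_0$ of $x_-$ is bounded. So there is a point $y$ with $\|y-x_-\|\leq\rho_0$ at distance at least $c\rho_0$ from all the $x_j$. Using (c), (b), \eqref{eq:Q} and $\nabla F(x_-)=0$, we obtain
\[
I-N\leq F_0(y)\leq F(y)+CN\leq F(x_-)+CN.
\]
Thus $W\geq-CN$. Since $W$ has mean zero, $\|W\|_{L^1}\leq CN$.

\emph{Step 3: separation.} For $c_1$ small, the points at distance at least $c_1\rho_0$ from all the $x_j$ fill at least half of the sphere. On this set $F_0-I\leq|W|+CQ$ by (c). Averaging and using (a), we find $\min F_0\leq I+CN$. By \eqref{eq:F0}, $U_i(x_i)\leq I+CN$ for every $i$. Consequently,
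\begin{equation}\label{eq:sepcritical}
W(x_i)+\sum_{j\neq i}(k_0-k_{\rho_0})(x_i,x_j)=U_i(x_i)+N-I\leq CN .
\end{equation}
The terms of the sum are nonnegative and $W(x_i)\geq-CN$. So $\|x_i-x_j\|^{-n}\leq CN$ for $i\neq j$, which is the separation bound.

\emph{Step 4: covering.} By separation, a ball of radius $r\geq\rho_0$ contains at most $CNr^n$ points. Hence $Q_\rho\leq CN$ for $\rho\geq\rho_0$, and the points at distance at least $L\rho_0$ from $x_+$ contribute at most $CNL^{-2}$ to $Q(x_+)$. By \eqref{eq:Q}, some $x_i$ lies within distance $C\rho_0$ of $x_+$. Now (b), $\nabla W(x_+)=0$ and \eqref{eq:sepcritical} give $W(x_+)\leq W(x_i)+CN\leq CN$. By \eqref{eq:maxprinciple}, $W_\rho\leq CN$ for all $\rho\geq\rho_0$.

If $y$ is at distance $\rho\in[\rho_0,2]$ from the configuration, then \eqref{eq:F0} and (c) give
\[
I-N\leq F_0(y)\leq F_\rho(y)+CN\leq I_\rho+CN .
\]
By (a), $\log(\rho/\rho_0)\leq C$, which is the covering bound.
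\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
For $-2<s<n$, apply Lemma \ref{lem:riesz} and Theorem \ref{thm:general}, noting that $\alpha>1/2$ means $s<n-1$. The case $s=n$ is Proposition \ref{prop:critical}. For $s>n$ both bounds in \eqref{eq:main} are known: the first is due to Kuijlaars and Saff \cite{KS}, and the second to Hardin, Saff and Whitehouse \cite{HSW}.
\end{proof}

\end{document}
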